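\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\He}{\mathrm{He}}
\newcommand{\Hess}{\operatorname{Hess}}

\begin{document}

\title{Embedded Minimal Surfaces from the Corners Crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Hoffman--Meeks conjecture predicts that an orientable surface of genus $g$ with $r\ge3$ ends has a proper minimal embedding in $\R^3$ exactly when $g\ge r-2$. We prove the existence half of this conjecture for every $r$ and every $g>\binom{r-1}{2}$. For each number of ends, this settles existence in all but finitely many genera.

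The surfaces consist of $r$ nearly parallel planes joined by small catenoidal necks. By a theorem of Traizet, such surfaces exist when the necks sit at a nondegenerate critical point of a multilevel logarithmic energy. For equal necks placed in an interlacing array, this energy is the zero-temperature Hamiltonian of the $\beta$-corners process, whose convexity was proved by Petrov and Xu. We use this convexity to produce nondegenerate critical points, and then continue them algebraically to neck sizes for which the surfaces are embedded.

The range $g>\binom{r-1}{2}$ is exactly the range covered by the embeddedness criterion in Traizet's theorem.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Overview}

We study the question of which topological types are realized by complete embedded minimal surfaces of finite total curvature in $\R^3$. Such a surface is diffeomorphic to a closed orientable surface of genus $g$ with $r$ points removed, and the removed points are its \emph{ends}. For $r\ge3$, the \emph{Hoffman--Meeks conjecture} asserts that the pair $(g,r)$ occurs if and only if
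\begin{equation*}
g\ge r-2;
\end{equation*}
see the survey of Meeks and P\'erez \cite{MP11}. Toward the ``only if'' half, Meeks, P\'erez, and Ros \cite{MPR19} bounded $r$ by a function of $g$. This paper concerns the ``if'' half.

\medskip

For $r=3$, every genus $g\ge1$ occurs, by the work of Costa \cite{Cos84} and of Hoffman and Meeks \cite{HM90}. Wohlgemuth \cite{Woh97} constructed examples with four ends. Weber and Wolf \cite{WW02} constructed minimal immersions with $r=g+2$ for arbitrarily large $r$, without a proof of embeddedness.

Embedded examples with any number of ends were first obtained by Kapouleas \cite{Kap97}, by desingularizing unions of coaxial catenoids and planes. Traizet \cite{Tra02} obtained such examples by joining parallel planes with small catenoidal necks. Both families have rotational symmetry, which restricts the genus to special values. For instance, in Traizet's dihedral family $g$ is a multiple of $r-2$. Traizet also found examples without symmetry \cite{Tra02}, \cite{Tra08}, and a way to add ends one at a time \cite{Tra10}. To our knowledge, it was not known that for each $r$ all sufficiently large genera occur.

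\medskip

Traizet's theorem reduces existence to a finite-dimensional problem. The necks are arranged in levels. Necks on the same level interact logarithmically, and necks on adjacent levels interact with the opposite sign. One needs a critical point of the total energy whose Hessian has the largest possible rank. Because of the mixed signs, this is hard to verify without symmetry.

An energy with the same signs appears in random matrix theory. Gorin and Marcus \cite{GM20} showed that, as $\beta\to\infty$, the $\beta$-corners process freezes on the roots of the successive derivatives of a polynomial. We call this array the \emph{corners crystal}. In order to treat a perturbation of the process, Petrov and Xu \cite{PX26} proved that the underlying Hamiltonian is strictly convex on the set of interlacing arrays with a given top row. Our starting point is that their Hamiltonian is the energy of Traizet's necks when level $k$ has $k$ necks and all necks have the same size.

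\subsection{Main results}

First, we prove (Theorem~\ref{thm:main}) that for all
\begin{equation}\label{eq:range}
r\ge3,\qquad g>\binom{r-1}{2},
\end{equation}
there is a complete, properly embedded minimal surface in $\R^3$ of finite total curvature, with genus $g$ and $r$ ends.

Second, we show (Theorem~\ref{thm:configurations}) that for $r\ge4$ the configurations which satisfy all hypotheses of Traizet's theorem, including its embeddedness criterion, realize exactly the genera in \eqref{eq:range}. For fixed $r$, the number of such configurations grows at least like $g^{r-4}$.

\medskip

We use configurations with $1,2,\ldots,r-2,m$ necks on the successive levels, where $m\ge r$. The proof has three steps.
\begin{itemize}
\item On the first $r-2$ levels, with equal necks, the corners crystals form a manifold of critical points. The convexity from \cite{PX26} shows that this manifold accounts for the whole kernel of the Hessian. A small change of one neck size then selects a nondegenerate critical point near the crystal of a Hermite polynomial.
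\item We insert the last level with a very small neck size, as clusters around the zeros of the derivative of the preceding level's polynomial.
\item The equations are algebraic, so nondegenerate solutions persist for generic neck sizes. When $m\ge r$, these include sizes that give embedded surfaces.
\end{itemize}

The gluing theorem is Traizet's, and we use it as stated in Theorem~\ref{thm:traizet}. We also credit to his papers \cite{Tra02}, \cite{Tra08} the encoding of levels by polynomials, and the devices of degenerating the neck sizes and of arguing for generic sizes. We believe that the quadratic lower bound on the genus (Proposition~\ref{prop:bound}) is also his, and we claim no novelty for it. The electrostatic description of Hermite zeros is due to Stieltjes; see \cite[Section~6.7]{Sze75}.

\subsection{Further directions}

We do not prove the whole Hoffman--Meeks conjecture. Our results say nothing about its nonexistence half. They also leave out the genera $r-2\le g\le\binom{r-1}{2}$, which are $g=2,3$ for four ends and $g=3,\ldots,6$ for five. By Proposition~\ref{prop:bound}, these cases require more than Theorem~\ref{thm:traizet}. The threshold $g=\binom{r-1}{2}$ seems the most accessible, since the corners crystal gives balanced configurations of this genus (Remark~\ref{rmk:threshold}). Finally, the continuation step is not constructive, so we do not locate the necks of the embedded surfaces.

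\subsection{Notation}

Throughout, $r$ is the number of ends and $g$ is the genus. Superscripts label levels, and subscripts label points within a level. For real tuples $x$ and $y$ we set
\begin{equation*}
V(x)=\prod_{i<j}|x_i-x_j|,\qquad \Pi(x,y)=\prod_{i,j}|x_i-y_j|.
\end{equation*}
We write $\Hess H(v)$ for the value of the Hessian quadratic form of $H$ on a vector $v$. The monic Hermite polynomial $\He_n(x)=x^n-\binom n2x^{n-2}+\cdots$ has simple real zeros and satisfies
\begin{equation}\label{eq:hermite_ode}
\He_n''-x\He_n'+n\He_n=0.
\end{equation}

\subsection{Outline}

Section~\ref{sec:balanced} recalls Traizet's theorem and proves the genus bound. Sections~\ref{sec:crystal}, \ref{sec:last}, and~\ref{sec:continuation} carry out the three steps above. The main theorems are in Section~\ref{sub:main}.

\section{Balanced configurations}\label{sec:balanced}

\subsection{Setup}

\begin{definition}
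A \emph{configuration} with $r\ge3$ ends consists of
\begin{itemize}
\item a \emph{type} $(n_1,\ldots,n_{r-1})$ of positive integers;
\item nonzero \emph{sizes} $c_1,\ldots,c_{r-1}$;
\item points $p^k_i\in\C$, where $1\le k\le r-1$ and $1\le i\le n_k$.
\end{itemize}
Points on the same level or on adjacent levels must be distinct. With $n=\sum_kn_k$, the \emph{genus} of the configuration is $g=n-r+1$.
\end{definition}

One thinks of $p^k_i$ as the position of a neck of size $c_k$ joining the $k$th plane to the next one. Sizes must be positive in order to produce a surface, but we allow complex sizes in intermediate steps. Levels $0$ and $r$ are empty by convention. The \emph{force} on $p^k_i$ is
\begin{equation}\label{eq:force}
F^k_i=\sum_{j\ne i}\frac{2c_k^2}{p^k_i-p^k_j}
-\sum_{j=1}^{n_{k+1}}\frac{c_kc_{k+1}}{p^k_i-p^{k+1}_j}
-\sum_{j=1}^{n_{k-1}}\frac{c_kc_{k-1}}{p^k_i-p^{k-1}_j}.
\end{equation}
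Grouping the two terms contributed by each pair of points gives
\begin{equation}\label{eq:sum_rules}
\sum_{k,i}F^k_i=0,\qquad \sum_{k,i}p^k_iF^k_i=W,
\end{equation}
where
\begin{equation}\label{eq:W}
W=\sum_{k=1}^{r-1}n_k(n_k-1)c_k^2-\sum_{k=1}^{r-2}n_kn_{k+1}c_kc_{k+1}.
\end{equation}

A configuration is \emph{balanced} if all forces vanish, and then $W=0$. Translations and complex dilations preserve balance, so at a balanced configuration the $n\times n$ matrix $\partial F/\partial p$ has complex rank at most $n-2$. The configuration is \emph{nondegenerate} if the rank equals $n-2$.

Define the \emph{fluxes} $\phi_k=n_kc_k$, with $\phi_0=\phi_r=0$, and the \emph{growths} $Q_k=\phi_{k-1}-\phi_k$ for $1\le k\le r$. For real sizes, the growths are strictly increasing exactly when the sequence $\phi_0,\ldots,\phi_r$ is strictly concave.

\subsection{The gluing theorem}

\begin{theorem}[Traizet {\cite[Theorem~1]{Tra02}}]\label{thm:traizet}
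Consider a balanced nondegenerate configuration with positive sizes, and assume that the gradient of $W$ with respect to the sizes is nonzero. Then there is a family $M_t$, defined for small $t>0$, of complete unbranched minimal surfaces in $\R^3$ of finite total curvature, with genus $n-r+1$ and $r$ embedded ends. If
\begin{equation}\label{eq:ordered}
Q_1<Q_2<\cdots<Q_r,
\end{equation}
then $M_t$ is embedded for all small $t$.
\end{theorem}

The numbers $Q_k$ are the limiting logarithmic growths of the ends. We call a configuration \emph{admissible} if it satisfies all the hypotheses of Theorem~\ref{thm:traizet}, including \eqref{eq:ordered}.

\subsection{The genus bound}

The next statement is not needed for existence. It shows that \eqref{eq:range} is optimal for admissible configurations, and it explains why interlacing arrays are the right place to start.

\begin{proposition}\label{prop:bound}
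A balanced configuration with positive sizes and $Q_1\le\cdots\le Q_r$ has genus $g\ge\binom{r-1}{2}$. If equality holds, then, up to reversing the order of the levels, $n_k=k$ and all sizes are equal. In particular, \eqref{eq:ordered} implies $g>\binom{r-1}{2}$.
\end{proposition}

\begin{proof}
For sequences that vanish at $0$ and $r$, consider the Euclidean norm $\|\phi\|^2=\sum_{k=1}^r(\phi_k-\phi_{k-1})^2$. Formula \eqref{eq:W} reads $W=\frac12\|\phi\|^2-\sum_k\phi_k^2/n_k$. Since $W=0$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
\frac12\|\phi\|^2=\sum_{k=1}^{r-1}\frac{\phi_k^2}{n_k}\ge\frac1n\Bigl(\sum_k\phi_k\Bigr)^2.
\end{equation}

For $1\le j\le r-1$, let $T_j(k)=\min(j,k)\,(r-\max(j,k))/r$. Comparing second differences shows that $\phi=\sum_ja_jT_j$, with $a_j=Q_{j+1}-Q_j\ge0$. We have $\|T_j\|^2=j(r-j)/r$ and $\sum_kT_j(k)=j(r-j)/2$. Therefore
\begin{equation}\label{eq:triangle}
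\sum_k\phi_k=\sum_j\frac{\sqrt{rj(r-j)}}{2}\,a_j\|T_j\|\ge\frac{\sqrt{r(r-1)}}{2}\,\|\phi\|.
\end{equation}
Together, \eqref{eq:CS} and \eqref{eq:triangle} give $n\ge\binom r2$, which is $g\ge\binom{r-1}{2}$.

Suppose that equality holds. The $T_j$ are linearly independent, so equality in \eqref{eq:triangle} forces $\phi$ to be a multiple of $T_1$ or $T_{r-1}$. After a reversal, $\phi_k$ is proportional to $k$ for $k\le r-1$. Equality in \eqref{eq:CS} says that $c_k=\phi_k/n_k$ is constant. Since $n=\binom r2$, we get $n_k=k$. In this case $Q_1=Q_2$, so \eqref{eq:ordered} fails.
\end{proof}

\subsection{Pinning the second level}

From now on all types begin with $n_1=1$ and $n_2=2$. We remove the translations and dilations by setting $p^2=(1,-1)$.

\begin{definition}\label{def:pinned}
Given nonzero sizes $c_2,\ldots,c_{r-1}$, the \emph{pinned system} consists of the equations $F^k_i=0$ with $k\ge3$, in the unknowns $p^k_i$ with $k\ge3$, where $p^2=(1,-1)$. A solution is \emph{regular} if points on the same or adjacent levels are distinct and the Jacobian determinant of the system is nonzero.
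\end{definition}

The pinned system involves neither $c_1$ nor $p^1_1$. For the type $(1,2)$ it is empty, and we regard it as having one regular solution.

\begin{lemma}\label{lem:pinned}
Let $c_1,\ldots,c_{r-1}$ be nonzero sizes with $W=0$. A regular solution of the pinned system, completed by $p^1_1=0$, is a balanced nondegenerate configuration. Moreover, $\partial W/\partial c_1\ne0$.
\end{lemma}

\begin{proof}
The force
\begin{equation*}
F^1_1=-c_1c_2\Bigl(\frac1{p^1_1-1}+\frac1{p^1_1+1}\Bigr)
\end{equation*}
vanishes at $p^1_1=0$, and its derivative there is $2c_1c_2\ne0$. Thus all forces outside level $2$ vanish. By \eqref{eq:sum_rules}, we have $F^2_1+F^2_2=0$ and $F^2_1-F^2_2=W=0$, so the configuration is balanced.

Delete the two rows and the two columns of $\partial F/\partial p$ that belong to level $2$. The remaining matrix is block diagonal. Its blocks are $2c_1c_2$ and the Jacobian matrix of the pinned system, so it is invertible. Hence the rank is $n-2$. Finally, $\partial W/\partial c_1=-2c_2$.
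\end{proof}

\section{The corners crystal}\label{sec:crystal}

In this section $N\ge3$, and the type is $(1,2,\ldots,N)$. Let $\mathcal C$ be the open set of real arrays $\mathbf Y=(y^1,\ldots,y^N)$, $y^k\in\R^k$, that interlace strictly:
\begin{equation*}
y^{k+1}_i>y^k_i>y^{k+1}_{i+1},\qquad 1\le i\le k\le N-1.
\end{equation*}
On $\mathcal C$, the forces \eqref{eq:force} with real sizes are the partial derivatives of
\begin{equation}\label{eq:energy}
2\sum_{k=1}^Nc_k^2\log V(y^k)-\sum_{k=1}^{N-1}c_kc_{k+1}\log\Pi(y^k,y^{k+1}).
\end{equation}
The Hessian matrix of \eqref{eq:energy} is therefore the matrix $\partial F/\partial p$. We write $H$ for the function \eqref{eq:energy} with $c_1=\cdots=c_N=1$. When $y^N$ is held fixed, $H$ is twice the unperturbed effective Hamiltonian of \cite{PX26}, up to an additive constant.

\subsection{Convexity}

We use the following inequality.

\begin{lemma}[Petrov--Xu {\cite[Lemma~5.4]{PX26}}]\label{lem:alternating}
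For $\ell\ge2$, real numbers $t_1>\cdots>t_\ell$, and $u\in\R^\ell$, we have
\begin{equation*}
\sum_{i<j}(-1)^{i+j}\frac{(u_i-u_j)^2}{(t_i-t_j)^2}\le0.
\end{equation*}
Equality holds only for constant $u$.
\end{lemma}

For $\mathbf Y\in\mathcal C$ and a real array $v=(v^k_i)$, put
\begin{equation*}
E_k=\sum_{i<j}\frac{(v^k_i-v^k_j)^2}{(y^k_i-y^k_j)^2},\qquad
X_k=\sum_{i,j}\frac{(v^k_i-v^{k+1}_j)^2}{(y^k_i-y^{k+1}_j)^2}.
\end{equation*}
Since $E_1=0$, differentiating twice gives
\begin{equation*}
\Hess H(v)=\sum_{k=1}^{N-1}X_k-2\sum_{k=1}^NE_k=\sum_{k=1}^{N-1}(X_k-E_k-E_{k+1})-E_N.
\end{equation*}
Apply Lemma~\ref{lem:alternating} to the union of levels $k$ and $k+1$. It shows that $X_k-E_k-E_{k+1}\ge0$, with equality only if $v$ is constant on this union. Consequently, at every point of $\mathcal C$,
\begin{equation}\label{eq:convexity}
\Hess H(v)>0\qquad\text{whenever } v\ne0 \text{ and } v^N=0.
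\end{equation}
This is \cite[Proposition~5.5]{PX26}. At the crystals defined next, it also follows from the Gaussian integrals in \cite[Section~3.4]{GM20}.

\subsection{The critical manifold}

For $z=(z_1>\cdots>z_N)$, let $P_N(x)=\prod_i(x-z_i)$ and $P_{k-1}=P_k'/k$. The \emph{corners crystal} $\mathsf Y(z)$ is the array whose $k$th level consists of the zeros of $P_k$. By Rolle's theorem it lies in $\mathcal C$. It depends smoothly on $z$, and its top row is $z$. So the crystals form an $N$-dimensional submanifold of $\mathcal C$.

In the corners process the top row is held fixed. Here it is free, and we need to know that it is balanced as well.

\begin{proposition}\label{prop:morse_bott}
Every $\mathsf Y(z)$ is a critical point of $H$ with respect to all variables, including the top row. At this point $\Hess H\ge0$, and $\Hess H(v)=0$ if and only if $v$ is tangent to the manifold of crystals.
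\end{proposition}

\begin{proof}
Let $x=y^k_i$ be a zero of $P_k$. For $k\ge2$,
\begin{equation*}
\sum_{j\ne i}\frac{2}{x-y^k_j}=\frac{P_k''(x)}{P_k'(x)}=\frac{P_{k-1}'(x)}{P_{k-1}(x)}=\sum_j\frac1{x-y^{k-1}_j}.
\end{equation*}
So the first and third sums in \eqref{eq:force} cancel, and for $k=1$ both are empty. The second sum is empty for $k=N$. For $k<N$ it equals $P_{k+1}'(x)/P_{k+1}(x)=0$. Hence $\nabla H(\mathsf Y(z))=0$ for all $z$.

Differentiating this identity in $z$ shows that the Hessian matrix annihilates the tangent vectors to the manifold of crystals. Given any $v$, let $t$ be the tangent vector with $t^N=v^N$. Then $\Hess H(v)=\Hess H(v-t)$, and the top row of $v-t$ vanishes. By \eqref{eq:convexity}, this quantity is positive unless $v=t$.
\end{proof}

\begin{remark}\label{rmk:threshold}
With $N=r-1$, the crystals are balanced configurations that attain equality in Proposition~\ref{prop:bound}. Their growths are $-1,\ldots,-1,r-1$, and the matrix $\partial F/\partial p$ has corank $r-1$. For $r\ge4$ they thus violate both \eqref{eq:ordered} and nondegeneracy.
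\end{remark}

\subsection{Removing the degeneracy}

We recall the observation of Stieltjes in the form we need.

\begin{lemma}\label{lem:stieltjes}
For $\ell\ge1$, the zeros $w_1>\cdots>w_\ell$ of $\He_\ell$ form a critical point of
\begin{equation*}
U_\ell(w)=\frac12\sum_iw_i^2-2\log V(w),
\end{equation*}
and $\Hess U_\ell$ is positive definite there. They satisfy $\sum_iw_i=0$ and $\sum_iw_i^2=\ell(\ell-1)$.
\end{lemma}

\begin{proof}
By \eqref{eq:hermite_ode}, we have $\sum_{j\ne i}2/(w_i-w_j)=\He_\ell''(w_i)/\He_\ell'(w_i)=w_i$. The Hessian is
\begin{equation*}
\Hess U_\ell(v)=\sum_iv_i^2+2\sum_{i<j}\frac{(v_i-v_j)^2}{(w_i-w_j)^2}.
\end{equation*}
The two sums are read off from the leading coefficients of $\He_\ell$.
\end{proof}

\begin{proposition}\label{prop:seed}
Let $c_2=\cdots=c_{N-1}=1$ and $c_N=1+\varepsilon$. For every small real $\varepsilon\ne0$, the pinned system of type $(1,\ldots,N)$ has a regular solution that is real and strictly interlacing. As $\varepsilon\to0$, it converges to the crystal of $\He_N$.
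\end{proposition}

\begin{proof}
Let $\mathcal A\subset\mathcal C$ be the slice on which $y^1=0$ and $y^2=(1,-1)$. For the given sizes, and $c_1=1$, the function \eqref{eq:energy} is
\begin{equation*}
H_\varepsilon=H+\varepsilon\bigl[4\log V(y^N)-\log\Pi(y^{N-1},y^N)\bigr]+2\varepsilon^2\log V(y^N).
\end{equation*}
The value of $c_1$ affects its restriction to $\mathcal A$ only by an additive constant. A critical point of $H_\varepsilon|_{\mathcal A}$ with invertible Hessian is a regular solution of the pinned system.

\medskip\noindent\textbf{Step 1.}
We identify the critical manifold in the slice. Let $e_1,e_2$ be the first two elementary symmetric polynomials of $z$. Then
\begin{equation*}
P_2(x)=x^2-\frac{2e_1}{N}\,x+\frac{2e_2}{N(N-1)}.
\end{equation*}
Thus $\mathsf Y(z)\in\mathcal A$ exactly when $z$ belongs to
\begin{equation*}
S=\Bigl\{z_1>\cdots>z_N:\ \sum_iz_i=0,\ \sum_iz_i^2=N(N-1)\Bigr\}.
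\end{equation*}
The two constraints have independent gradients, so $S$ is a manifold. By Proposition~\ref{prop:morse_bott}, $\mathcal M=\mathsf Y(S)$ consists of critical points of $H|_{\mathcal A}$.

Let $v$ be tangent to $\mathcal A$ at a point of $\mathcal M$, and suppose that $\Hess H(v)=0$. By the same proposition, $v$ is the derivative of $\mathsf Y(z)$ in some direction $\dot z$. Since $v^2=0$, the coefficients of $P_2$ are stationary in this direction, and so $\dot z$ is tangent to $S$. As $\Hess H\ge0$, the Hessian of $H|_{\mathcal A}$ is therefore positive definite transversally to $\mathcal M$.

\medskip\noindent\textbf{Step 2.}
We compute the first-order perturbation on $\mathcal M$. For a crystal,
\begin{equation*}
\Pi(y^{N-1},z)=\prod_i\frac{|P_N'(z_i)|}{N}=\frac{V(z)^2}{N^N}.
\end{equation*}
Hence, for $z\in S$,
\begin{equation}\label{eq:first_order}
\partial_\varepsilon H_\varepsilon\big|_{\varepsilon=0}(\mathsf Y(z))=2\log V(z)+N\log N=\mathrm{const}-U_N(z).
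\end{equation}
By Lemma~\ref{lem:stieltjes}, the vector $z^\circ$ of zeros of $\He_N$ lies in $S$. It is a critical point of $U_N$ in $\R^N$ with positive definite Hessian, and so it is also such a critical point of $U_N|_S$. Thus \eqref{eq:first_order} has a nondegenerate critical point at $z^\circ$.

\medskip\noindent\textbf{Step 3.}
Choose coordinates $(s,u)$ on $\mathcal A$, centered at $\mathsf Y(z^\circ)$, in which $\mathcal M=\{u=0\}$. By Step~1, $\partial_uH(s,0)=0$ and $\partial_u^2H(s,0)$ is invertible. The implicit function theorem solves $\partial_uH_\varepsilon=0$ by a smooth function $u(s,\varepsilon)$ with $u(s,0)=0$.

Put $h(s,\varepsilon)=H_\varepsilon(s,u(s,\varepsilon))$. The function $h(s,0)$ is constant, because $\mathcal M$ consists of critical points of $H$. The derivative $\partial_\varepsilon h(s,0)$ is the function \eqref{eq:first_order}. Therefore
\begin{equation*}
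\tilde h(s,\varepsilon)=\frac{h(s,\varepsilon)-h(s,0)}{\varepsilon}
\end{equation*}
extends smoothly to $\varepsilon=0$, and $\tilde h(\cdot,0)$ has a nondegenerate critical point at $s=0$. For small $\varepsilon$, this persists as a nondegenerate critical point $s(\varepsilon)$ of $\tilde h(\cdot,\varepsilon)$, with $s(\varepsilon)\to0$.

The point $\bigl(s(\varepsilon),u(s(\varepsilon),\varepsilon)\bigr)$ is critical for $H_\varepsilon|_{\mathcal A}$. By the Schur complement formula, its Hessian determinant is
\begin{equation*}
\det\bigl(\partial_u^2H_\varepsilon\bigr)\,\det\bigl(\varepsilon\,\partial_s^2\tilde h\bigr),
\end{equation*}
which is nonzero for small $\varepsilon\ne0$.
\end{proof}

\section{The last level}\label{sec:last}

We now add a level with an arbitrary number $m$ of necks. Its size will be small and negative, which is harmless at this stage. We call two solutions \emph{distinct} if they do not differ merely by relabeling points within levels. Set
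\begin{equation*}
D(N,m)=\binom{m+N-2}{N-2},
\end{equation*}
the number of ways to write $m$ as an ordered sum of $N-1$ nonnegative integers.

\begin{proposition}\label{prop:last}
Let $N\ge2$ and $m\ge1$. There are nonzero sizes $c_2,\ldots,c_{N+1}$ for which the pinned system of type $(1,\ldots,N,m)$ has at least $D(N,m)$ distinct regular solutions.
\end{proposition}

\begin{proof}
For $N\ge3$, fix sizes $c_2,\ldots,c_N>0$ and a regular solution $\mathbf Y_*$ as in Proposition~\ref{prop:seed}. For $N=2$, take $c_2=1$ and the empty solution. In both cases level $N$ is a vector $z_*$ with distinct real entries. Let $\mathbf Y$ denote the unknowns on levels $3,\ldots,N$, and let $z$ denote level $N$. (For $N=2$ we keep $z=z_*$ fixed.)

The function
\begin{equation*}
\psi_z(x)=c_N\sum_{j=1}^N\frac1{x-z_j}
\end{equation*}
has, for $z=z_*$, one zero in each of the $N-1$ gaps of $z_*$, and its derivative at these zeros is negative. For complex $z$ near $z_*$, denote the zeros by $x_\alpha(z)$, $1\le\alpha\le N-1$, and let
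\begin{equation*}
b_\alpha(z)=\bigl(-\psi_z'(x_\alpha(z))\bigr)^{1/2},\qquad b_\alpha(z_*)>0.
\end{equation*}
These functions are holomorphic in $z$.

Fix a decomposition $m=m_1+\cdots+m_{N-1}$ with $m_\alpha\ge0$. Put $c_{N+1}=-\tau^2$, and write the points of the new level as
\begin{equation}\label{eq:cluster}
q_{\alpha,i}=x_\alpha(z)+\frac{\tau\,w_{\alpha,i}}{b_\alpha(z)},\qquad 1\le i\le m_\alpha.
\end{equation}
We take $w_\alpha=(w_{\alpha,i})_i$ near the zeros of $\He_{m_\alpha}$. Let $F_{\alpha,i}$ be the force on $q_{\alpha,i}$. Then
\begin{equation*}
\frac{F_{\alpha,i}}{c_{N+1}}=-\sum_{(\gamma,j)\ne(\alpha,i)}\frac{2\tau^2}{q_{\alpha,i}-q_{\gamma,j}}-\psi_z(q_{\alpha,i}).
\end{equation*}
The terms with $\gamma\ne\alpha$ are $O(\tau^2)$, and $\psi_z(q_{\alpha,i})=-\tau b_\alpha w_{\alpha,i}+O(\tau^2)$. Therefore
\begin{equation}\label{eq:rescaled}
\frac{F_{\alpha,i}}{\tau\,b_\alpha\,c_{N+1}}=w_{\alpha,i}-\sum_{j\ne i}\frac2{w_{\alpha,i}-w_{\alpha,j}}+O(\tau),
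\end{equation}
and the left-hand side extends holomorphically in $(\mathbf Y,w,\tau)$ to $\tau=0$. The new level changes the forces on level $N$ by a holomorphic term of order $\tau^2$. It does not act on the lower levels.

Replace the equations for the new level by their rescaled versions \eqref{eq:rescaled}. At $\tau=0$ the system splits into the old pinned system for $\mathbf Y$ and the equations $\nabla U_{m_\alpha}(w_\alpha)=0$, one for each nonempty cluster. It is solved by $\mathbf Y_*$ together with the Hermite zeros. Its Jacobian matrix there is block diagonal, and it is invertible by the regularity of $\mathbf Y_*$ and Lemma~\ref{lem:stieltjes}. The implicit function theorem gives a solution with invertible Jacobian for all small $\tau$.

For $\tau\ne0$, the substitution \eqref{eq:cluster} is an invertible holomorphic change of variables, and the factors $\tau b_\alpha c_{N+1}$ are nonzero. So the original pinned system also has an invertible Jacobian at this solution. For small $\tau\ne0$, the new points are distinct from one another and from level $N$. Thus the solution is regular.

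There are finitely many decompositions of $m$, so one small $\tau\ne0$ serves all of them. Different decompositions place different numbers of points near the $x_\alpha(z_*)$, and hence give distinct solutions.
\end{proof}

\section{Continuation in the neck sizes}\label{sec:continuation}

In this section $N\ge2$, the type is $(1,2,\ldots,N,m)$, and the number of ends is $r=N+2$. We write $\mathbf c=(c_2,\ldots,c_{N+1})$.

\subsection{Generic sizes}

\begin{proposition}\label{prop:generic}
There is a nonzero polynomial $\Delta$ on $\C^N$ such that, whenever $\Delta(\mathbf c)\ne0$, the pinned system has at least $D(N,m)$ distinct regular solutions.
\end{proposition}

\begin{proof}
Let $Z\subset\C^N$ be the set of $\mathbf c$ with nonzero entries for which there are at least $D=D(N,m)$ distinct regular solutions. Consider the set of tuples consisting of such a $\mathbf c$ and $D$ distinct regular solutions. After clearing denominators, this set is described by a finite Boolean combination of polynomial equations. In other words, it is constructible. Its projection is $Z$, which is therefore constructible by Chevalley's theorem.

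By Proposition~\ref{prop:last}, $Z$ is nonempty. By the implicit function theorem, it is open in the Euclidean topology, and hence Zariski dense. A Zariski dense constructible subset of $\C^N$ contains the complement of a hypersurface.
\end{proof}

\subsection{Sizes with ordered growths}

Since $n_1=1$ and $n_2=2$, the only term of \eqref{eq:W} that involves $c_1$ is $-2c_1c_2$. So for $c_2\ne0$ the equation $W=0$ determines $c_1$ as a continuous function $c_1(\mathbf c)$. Let $\Omega$ be the set of $\mathbf c\in(0,\infty)^N$ such that $c_1(\mathbf c)>0$ and the resulting growths satisfy \eqref{eq:ordered}. This set is open in $\R^N$.

\begin{lemma}\label{lem:ordered}
If $m\ge N+2$, then $\Omega$ is nonempty.
\end{lemma}

\begin{proof}
Regard $W$ as a function of the fluxes. For $c_1=\cdots=c_N=1$, the contributions of the first $N$ levels to \eqref{eq:W} cancel, and
\begin{equation*}
W=\phi_{N+1}\Bigl(\frac{m-1}{m}\,\phi_{N+1}-N\Bigr).
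\end{equation*}
Consider the two concave sequences
\begin{equation*}
\phi^-=(0,1,\ldots,N,N,0),\qquad \phi^+=(0,1,\ldots,N,N+1,0).
\end{equation*}
We have
\begin{equation*}
W(\phi^-)=-\frac{N^2}{m}<0,\qquad W(\phi^+)=(N+1)\Bigl(1-\frac{N+1}{m}\Bigr)>0.
\end{equation*}
Add to both sequences a small positive multiple of $k(r-k)$. They become strictly concave, and the two signs are unchanged. On the segment joining them there is a strictly concave $\phi$ with $W(\phi)=0$. As $\phi_0=\phi_r=0$, its other entries are positive. The sizes $c_k=\phi_k/n_k$ give a point of $\Omega$.
\end{proof}

\subsection{Existence of embedded surfaces}\label{sub:main}

Call two configurations with the same type and sizes \emph{similar} if a Euclidean similarity of the plane, possibly reversing orientation, carries each level of one onto the same level of the other.

\begin{theorem}[Admissible configurations]\label{thm:configurations}
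Let $r\ge4$. An admissible configuration with $r$ ends and genus $g$ exists if and only if $g>\binom{r-1}{2}$. For such $g$, put
\begin{equation*}
m=g-\binom{r-2}{2}+1.
\end{equation*}
Then there are positive sizes for which at least $\frac14\binom{m+r-4}{r-4}$ pairwise nonsimilar configurations of type $(1,2,\ldots,r-2,m)$ are admissible.
\end{theorem}

\begin{proof}
The inequality is necessary by Proposition~\ref{prop:bound}. Conversely, let $g>\binom{r-1}{2}$ and $N=r-2$. The type $(1,\ldots,N,m)$ has genus
\begin{equation*}
\sum_k(n_k-1)=\binom N2+m-1=g.
\end{equation*}
The assumption on $g$ is equivalent to $m\ge N+2$. By Lemma~\ref{lem:ordered}, $\Omega$ is a nonempty open subset of $\R^N$. The nonzero polynomial $\Delta$ of Proposition~\ref{prop:generic} cannot vanish identically on such a set. Choose $\mathbf c\in\Omega$ with $\Delta(\mathbf c)\ne0$, and put $c_1=c_1(\mathbf c)$.

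For these sizes the pinned system has at least $D(N,m)=\binom{m+r-4}{r-4}$ distinct regular solutions. By Lemma~\ref{lem:pinned}, each of them gives a balanced nondegenerate configuration at which the gradient of $W$ is nonzero. The sizes are positive and satisfy \eqref{eq:ordered}, because $\mathbf c\in\Omega$. So these configurations are admissible.

A similarity between two of them preserves the second level $\{1,-1\}$. It is therefore one of the four maps $p\mapsto\pm p$, $p\mapsto\pm\bar p$. Each similarity class thus contains at most four of our configurations.
\end{proof}

\begin{theorem}[Embedded surfaces]\label{thm:main}
For all integers $r\ge3$ and $g>\binom{r-1}{2}$, there is a complete, properly embedded minimal surface in $\R^3$ of finite total curvature, with genus $g$ and exactly $r$ ends.
\end{theorem}

\begin{proof}
For $r=3$, the Costa--Hoffman--Meeks surfaces \cite{HM90} are complete and embedded, have finite total curvature, and exist in every genus $g\ge1$. For $r\ge4$, apply Theorem~\ref{thm:traizet} to an admissible configuration of genus $g$ given by Theorem~\ref{thm:configurations}. In both cases the embedding is proper, as is every complete minimal immersion of finite total curvature.
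\end{proof}

\end{document}
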